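\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{complem}[thm]{Complement}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\dd}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bH}{\mathbf H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

\title[Orbifold semistable reduction]{Orbifold semistable reduction\\ in all characteristics}
\author{Claude}
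\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove semistable reduction in every dimension and every characteristic,
with no change of the generic fiber, provided the total space is allowed to be
a stack with finite stabilizers. The method also gives orbifold resolutions of
arithmetic schemes, and of varieties over perfect fields.
\end{abstract}

\maketitle

By an {\it orbifold} we mean a quotient stack $\cY=[P/H]$, where $P$ is a
regular scheme and $H$ is a product of general linear groups that acts properly
on $P$, and freely on a dense open subset. The stabilizers are then finite group
schemes. Over $\mathbb C$, the coarse space of $\cY$ is an orbifold in the sense
of \cite{KO}. At points of residue characteristic $p$ the stabilizers may be
nonreduced. Local properties of $\cY$, and of divisors on $\cY$, are tested on $P$.

Let $D$ be a simple normal crossing ({\it snc}) divisor on a regular scheme $S$.
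A morphism $f:Y\to S$ is {\it semistable} if $Y$ is regular, $f^*D$ is snc, and
every locally closed stratum of $(Y,f^*D)$ is smooth over a stratum of $(S,D)$.
Equivalently, $Y$ is locally smooth over a scheme with equations
$t_i=\prod_j y_{ij}$, where the $t_i$ define the components of $D$.
Over a discrete valuation ring this is strict semistability.
The main result is the orbifold form of the semistable reduction conjecture.

\begin{thm}\label{main.thm}
Let $S$ be an integral affine scheme, of finite type over a field or over an
excellent Dedekind domain. Let $X$ be an integral scheme and $X\to S$ a dominant,
quasi-projective morphism with smooth generic fiber. Then there are a projective
alteration $S'\to S$, an orbifold $\cY$, and a proper morphism
$\pi:\cY\to X\times_SS'$ such that
\begin{enumerate}
\item $\pi$ is an isomorphism over the generic point of $S'$, and
\item $S'$ is regular and $\cY\to S'$ is semistable for some snc divisor on $S'$.
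\end{enumerate}
\end{thm}

Thus every smooth projective variety over a $p$-adic field has, after a finite
field extension, a proper semistable orbifold model. The proof also gives two
resolution theorems, in which there is no base change.

\begin{thm}\label{arith.thm}
Let $R$ be an excellent Dedekind domain and $X$ an integral, flat,
quasi-projective $R$-scheme with smooth generic fiber. Then there are an orbifold
$\cY$ and a proper, birational morphism $\pi:\cY\to X$, such that $\pi$ is an
isomorphism over the generic fiber, and the reduced closed fibers of
$\cY\to \spec R$ are snc divisors.
\end{thm}

\begin{thm}\label{field.thm}
Let $X$ be a quasi-projective variety over a perfect field, $U\subset X$ a smooth,
dense, open subset, and $\Delta$ an snc divisor on $U$. Then there are a smooth
orbifold $\cY$ and a proper, birational morphism $\pi:\cY\to X$, such that $\pi$
is an isomorphism over $U$, and the preimage of $\Delta\cup(X\setminus U)$ is an
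snc divisor.
\end{thm}

\begin{complem}\label{proj.comp}
In Theorems~\ref{main.thm}--\ref{field.thm}, the coarse space of $\cY$ is
projective over the target of $\pi$.
\end{complem}

One consequence involves only schemes.

\begin{cor}\label{finite.cor}
Let $K$ be a complete, discretely valued field with algebraically closed residue
field, and $X_K$ a smooth projective variety over $K$. Then, for some finite
extension $K'/K$, there is a finite, flat cover of $X_{K'}$ that has a
projective, strictly semistable model.
\end{cor}

In characteristic $0$ no stacks are needed. Resolution is due to Hironaka
\cite{Hir}, and semistable reduction is proved in \cite{KKMS} over curves and in
\cite{AbK, ALT} over any base. In other characteristics, semistable reduction of
curves is in \cite{DM}, and resolution in dimension $3$ is in \cite{CP}.

The closest results in all dimensions are those of de~Jong \cite{dJ96, dJ97}.
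They replace the generic fiber by an alteration, with no control over where it
is finite. Taking quotients gives models with quotient singularities. These
change the generic fiber birationally, and in characteristic $p$ also by a purely
inseparable extension. Hartl \cite{Har} obtains semistable models \'etale locally
on the rigid generic fiber. The orbifold modifications of Koll\'ar and Ou
\cite{KO} do preserve a prescribed locus, but they are built from resolutions of
local covers, and so depend on Hironaka's theorem.

Resolution by varieties over perfect fields has been the subject of recent
announcements. The report \cite{JS} sketches a proof when the characteristic is
large relative to the dimension, and it records the release of an anonymous Lean
project with a proof in every positive characteristic; see also \cite{Tian}.
We have not checked these and do not use them. In strong logarithmic form, such a
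result would supersede Theorem~\ref{field.thm}. We know of no way to deduce
Theorems~\ref{main.thm} and~\ref{arith.thm} from resolution over fields.

We do not remove the stabilizers, and the construction is not functorial.
The complex analytic question left open in \cite{KO} is not treated here.

The difficulty with de~Jong's method is that a fibration in curves has singular
fibers already over the generic point of $S$. We get around this by fibering a
tube around $X$, rather than $X$ itself.

\begin{exmp}
Work over a discrete valuation ring with uniformizer $t$. The projection of the
parabola $(x_2^2=x_1)$ to the $x_1$-axis is branched at the origin. Replace the
parabola by the tube $|x_2^2-x_1|\leq |t|$, and assume that $|2|=1$. The fiber of
the tube consists of two discs if $|x_1|>|t|$, and of one disc if
$|x_1|\leq |t|$. So the branch point has been replaced by the ideal $(x_1,t)$,
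and blowing this up does not change the generic fiber. The reason is that the
tube is invariant under the translations $x_i\mapsto x_i+tv_i$, which are
transitive on the generic fiber.

In characteristic $p$, the fiber of the tube $|x_2^p-x_1|\leq |t|^p$ is the disc
of radius $|t|$ around $\xi:=x_1^{1/p}$. Adjoining $\xi$ changes the generic
fiber. However, the family of discs is already defined over
$[\A^1_\xi/\alpha_p]$, where $\alpha_p$ acts by $\xi\mapsto \xi+t\epsilon$.
This is an orbifold that equals the $x_1$-axis over $t\neq 0$. Nonreduced
stabilizers arise in this way.
\end{exmp}

\begin{notation}\label{setup.not}
Let $T$ be a split torus over a ring $\Lambda$, acting on a $\Lambda$-algebra $R$,
and let $0\neq t\in R$. We consider two cases.
\begin{enumerate}
\item[(I)] $R=\Lambda$ is an excellent domain, and $T$ acts trivially on it.
\item[(II)] $\Lambda=k$ is a field, $R=k[t]$, and $T$ acts on $t$ by a nontrivial character.
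\end{enumerate}
For an $R$-scheme $Z$, its {\it generic part} is $Z\times_R\Frac R$.

Set $A_m:=\spec R[x_1,\dots,x_m]$ for $0\leq m\leq n$. Let $T$ act on each $x_i$
by a character. Fix integers $M_i\geq 1$, and let $v\in\Ga^n$ act by
$$
x_i\mapsto x_i+t^{M_i}v_i.
$$
This defines an action of a $\Lambda$-group $G=\Ga^n\rtimes T$ on every $A_m$,
and the projections $A_m\to A_{m-1}$ are equivariant. By transitivity,
$$
\mbox{a nonempty, $G$-invariant, open subset of $A_m$ contains the generic part.}
\eqno{(\ref{setup.not}.1)}
$$
In case (II) it even contains $(t\neq 0)$.

A {\it model} of $A_m$ is a normal, integral scheme $P$ of finite type over $A_m$,
with commuting actions of $G$ and of some $H=\GL_r$, $r\geq 0$, such that
\begin{enumerate}
\item[(a)] $P\to A_m$ is $G$-equivariant and $H$-invariant,
\item[(b)] $[P/H]\to A_m$ is proper, and an isomorphism over the generic part, and
\item[(c)] $P$ has an ample, $G$-linearized line bundle.
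\end{enumerate}
By (b), the map $H\times P\to P\times_{A_m}P$ is finite. In particular, all
$H$-orbits have dimension $\dim H$.

A stack with finite diagonal, of finite type over a Noetherian scheme, has a
finite cover by a scheme \cite[2.7]{EHKV} and a coarse space \cite{KM}.
Because of the finite cover, the valuative criterion of properness needs no
extension if the valuation ring has an algebraically closed fraction field.

Valuations are written multiplicatively, and $L^\circ$ is the valuation ring of
a valued field $L$.
\end{notation}

\begin{say}[Outline of the proof]\label{plan.say}
There are 4 steps. The first 3 make no reference to $X$.

\medskip
\ref{plan.say}.1 (Reduced fibers)
Any family acquires reduced fibers after an alteration of the base. We use a
canonical form of this, in which the base is replaced by a stack that is
birational to it. Being canonical, it is $G$-equivariant.
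See Section~\ref{sec.1}.

\medskip
\ref{plan.say}.2 (Discs and annuli)
View a model $P$ of $A_m$ as a family of stacky curves over $A_{m-1}$. In
Section~\ref{sec.2} we show that these curves are smooth over all open discs, and
nodal over suitable open annuli, that avoid finitely many centers and radii.

\medskip
\ref{plan.say}.3 (Nodal fibrations)
The centers and radii are algebraic functions on $A_{m-1}$, with poles and
branching that we cannot control. Translating them by the generic element of $G$
gives an invariant ideal, which is trivial on the generic part. Blowing it up and
applying (\ref{plan.say}.1) turns $P$ into a nodal family over a model of
$A_{m-1}$; see Section~\ref{sec.3}. By induction, every model of $A_n$ is
dominated by a regular $G$-scheme $W$; see Section~\ref{sec.4}.

\medskip
\ref{plan.say}.4 (Tubes)
Embed a torus bundle over $X$ into $A_n$. If the $M_i$ are large, then on a
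suitable model its birational transform is transversal to the $G$-orbits.
So its transform in $W$ has the same singularities as $W$, up to smooth
morphisms. This is done in Section~\ref{sec.5}.

\medskip
The induction by nodal fibrations is de~Jong's; it is used for weak resolution
in characteristic $0$ in \cite{AdJ, BP}. Rescaling a neighborhood by powers of
the boundary equation occurs in \cite[Sec.1]{KO}, and earlier in N\'eron's
smoothening and in the tubular neighborhoods of \cite{AS}. The stack in
(\ref{plan.say}.1) comes from \cite{AlK}. The use of definability in
(\ref{plan.say}.2) is in the spirit of \cite{HL}, and the annuli are handled by
the method of \cite{KK}.
\end{say}

\section{Reduced fibers}\label{sec.1}

We use the reduced fiber theorem \cite[2.1$'$]{BLR}, in the form given in
\cite[3.5.5]{Tem10}. Let $S$ be an integral Noetherian scheme, and
$\bar P\to S$ a dominant morphism of finite type with geometrically reduced
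generic fiber. Then there are an alteration $S_1\to S$ and a finite morphism
$N_1\to \bar P\times_SS_1$, which is an isomorphism over the generic point of
$S_1$, such that $N_1\to S_1$ is flat with geometrically reduced fibers.

\begin{prop}\label{red.prop}
Let $S$ be an integral affine scheme of finite type over $R$. Let $\bar P$ be an
integral, projective $S$-scheme with geometrically integral generic fiber, and
$P\subset\bar P$ open. Let $S^\circ\subset S$ be a normal, dense, open subset, over
which $P$ is smooth and $\bar P$ is flat with geometrically reduced fibers.

Then there are a normal, integral $S$-scheme $Q$ of finite type, with an action
of some $H'=\GL_{r'}$, and an $H'$-equivariant finite morphism
$N\to P\times_SQ$, with the following properties.
\begin{enumerate}
\item $[Q/H']\to S$ is proper. Both this map and $N\to P\times_SQ$ are
isomorphisms over $S^\circ$.
\item $N\to Q$ is flat with geometrically reduced fibers.
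\item Let $S'$ be a normal, integral, Noetherian scheme, or the spectrum of a
valuation ring. Let $S'\to Q$ be a morphism whose generic point lies over
$S^\circ$. Then $N\times_QS'$ is the normalization of the closure of the generic
fiber in $P\times_SS'$.
\item If $G$ acts compatibly on $S$, $P$, $\bar P$ and on an ample line bundle of
$\bar P$, then it acts on $Q$ and $N$, commuting with $H'$, and $Q$ has an ample,
$G$-linearized line bundle.
\end{enumerate}
\end{prop}

Proof. We follow the construction of the stack of branchvarieties in \cite{AlK}.
Fix an ample $\OO(1)$ on $\bar P$, linearized in case (4), and choose $N_1\to S_1$
as above. View the fibers of $N_1$, and the fibers of $\bar P$ over $S^\circ$, as
coherent algebras $\cA$ on the fibers of $\bar P$. They have the same Hilbert
polynomial. Choose $d$ such that all these $\cA(d)$ are globally generated and
have no higher cohomology, and set $r':=h^0(\cA(d))$.

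Let $Q'\to S$ parametrize flat families of coherent algebras with this Hilbert
polynomial and these two properties, with geometrically reduced fibers, together
with a basis of the sections of $\cA(d)$. The basis presents $\cA$ as a quotient
of $\OO(-d)^{r'}$. Algebra structures on a flat quotient are parametrized by an
affine scheme, and the other conditions are open. So $Q'$ is quasi-affine over a
Quot scheme.

Over a discrete valuation ring, a flat family $\cA$ with reduced closed fiber is
the integral closure of $\OO_{\bar P}$ in the generic fiber of $\cA$. Hence the
affine diagonal of $[Q'/H']\to S$ satisfies the valuative criterion, and so it
is finite. Therefore the image of $S_1$ in $[Q'/H']$ is closed, and proper over
$S$.

The algebra $\OO_{\bar P}$ gives a section of $[Q'/H']$ over $S^\circ$. This is a
closed immersion, since $\OO_{\bar P}$ has no automorphisms. Its closure is the
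image of $S_1$, because both are irreducible with the same generic point. Let $Q$
be the normalization of the preimage of this closure in $Q'$, and $N$ the
spectrum of the universal algebra, restricted to $P$. Then (1) and (2) hold.
So does (4), using the Pl\"ucker line bundle of the Quot scheme.

For (3) we need to see that $N\times_QS'$ is normal. If $S'$ is Noetherian, this
follows from Serre's criterion: the base is normal, the fibers are reduced, and
the generic fiber is smooth. A valuation ring is a filtered union of normal
subrings of finite type over $R$, and the claim passes to the limit. \qed

\section{Discs and annuli}\label{sec.2}

In this section and the next we fix a model $(P,H)$ of $A_m$, with $m\geq 1$.
Set
$$
h:=\dim H,\quad A:=R[x_1,\dots,x_{m-1}],\quad x:=x_m,
$$
and let $F$ be an algebraic closure of $\Frac A$.

\begin{defn}
A {\it test field} is an algebraically closed field $L$, with a nontrivial
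valuation of any rank, and a homomorphism $A\to L^\circ$ that is injective on $R$.
We write $L\supset F$ if this homomorphism has been extended to $F$.

For a birational morphism $C\to \spec L^\circ[x]$, let $P_C$ be the normalization
of the closure of the generic fiber in $P\times_{A_m}C$. The generic fiber of
$P_C$ is an $H$-torsor over that of $C$, and the $H$-action extends to $P_C$. The
closed fibers over $L^\circ$ are denoted by $\tilde C$ and $\tilde P_C$.

Let $a,\rho,\epsilon\in L^\circ$, with $\rho\neq 0$ and $0<|\epsilon|<1$. The
{\it disc chart} and the {\it annulus chart} are
$$
C(a,\rho):=\spec L^\circ[y],\qquad
C(a,\rho,\epsilon):=\spec L^\circ[y,y']/(yy'-\epsilon),
$$
where $x=a+\rho y$. The origin of $\tilde C$ is the {\it marked point.} The points
that specialize to it form the open disc $|x-a|<|\rho|$, resp.\ the open annulus
$|\rho\epsilon|<|x-a|<|\rho|$.

We say that $\tilde P_C$ is {\it nodal} at a closed point if its completion there
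is given by $y_1y_2=0$, in the variables $y_1,y_2,z_1,\dots,z_h$.

A disc (resp.\ annulus) chart $C$ is {\it good} if there is a closed point
$\zeta\in\tilde P_C$ over the marked point, such that $\tilde P_C$ is smooth
(resp.\ nodal) at $\zeta$, and the fiber of $P_C\to C$ has dimension $\leq h$ at
$\zeta$.
\end{defn}

\begin{lem}\label{def.lem}
For every chart $C$, the scheme $P_C$ is flat and finitely presented over
$L^\circ$, and finite over $P\times_{A_m}C$. The fiber $\tilde P_C$ is reduced, of
pure dimension $h+1$.

Being good is equivalent to a Boolean combination, independent of $L$, of
inequalities $|f|\leq |f'|$ with $f,f'\in A[a,\rho]$, resp.\
$f,f'\in A[a,\rho,\epsilon]$. In particular, it is unaffected by extensions of $L$.
\end{lem}

Proof. Treat $a,\rho$ (and $\epsilon$) as variables, and let $A'$ be the resulting
polynomial ring over $A$. Over $A'$ there is a universal chart $C'$. Let
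$S\subset\spec A'$ be an integral closed subscheme that dominates $\spec R$, and
on which $\rho$ (and $\epsilon$) is not identically $0$. Apply (\ref{red.prop}) to
the closure of the generic fiber of $P\times_{A_m}C'_S\to S$, with any projective
compactification. We get $S^\circ$ and $N\to Q$. Shrink $S^\circ$ so that
$P\times_{A_m}C'_S$ is flat over it.

A chart $C$ gives a morphism $\spec L^\circ\to\spec A'$. By Noetherian induction,
finitely many of the sets $S^\circ$ contain the generic points of all such
morphisms. If the generic point is in $S^\circ$, then the morphism lifts to $Q$,
and $P_C$ is the pull-back of $N$ by (\ref{red.prop}.3). This proves the first
part.

Next we claim that $\tilde P_C$ is nodal at $\zeta$ if its local ring agrees with
that of $(y_1y_2=0)$ modulo the cube of the maximal ideal. Indeed, it is then a
hypersurface singularity, and the Morse lemma puts it in the form
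$y_1y_2=\phi(z_1,\dots,z_h)$. The singular locus contains the orbit of $\zeta$,
which has dimension $h$. This forces $\phi=0$.

So there is a constructible set $Q^{\rm good}\subset Q$, such that $C$ is good iff
there is a lift to $Q(L^\circ)$ that specializes into $Q^{\rm good}$. This is a
first order condition in the valued field $L$, with parameters from $A$. The
second part follows, since algebraically closed, nontrivially valued fields admit
elimination of quantifiers \cite{Rob}. \qed

\begin{lem}\label{disc.lem}
There is a finite set $\Sigma\subset F$ such that, for every test field
$L\supset F$, every disc chart whose open disc is disjoint from $\Sigma$ is good.
\end{lem}

Proof. Write each polynomial in the formula of (\ref{def.lem}) as
$f=\sum_jf_j(a)\rho^j$. Let $\Sigma$ be the set of roots of all the nonzero $f_j$.

Extend $L$ by a unit $w$ whose residue is transcendental. The charts $C(a,\rho)$
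and $C(a,w\rho)$ are the same, and $|f(a,w\rho)|=\max_j|f_j(a)||\rho|^j$. So
whether $C(a,\rho)$ is good depends only on $|\rho|$ and on the values $|f_j(a)|$.

Assume that the open disc of $C:=C(a,\rho)$ is disjoint from $\Sigma$. Factoring
the $f_j$, we see that $|f_j(a+\rho u)|=|f_j(a)|$ for all $u\in L^\circ$ outside
finitely many residue classes. It is thus enough to show that $C(a+\rho u,\rho)$
is good for all but finitely many residue classes of $u$. This chart is $C$, with
the marked point moved to the residue of $u$.

The map $\tilde P_C\to\tilde C$ is surjective, since $[P_C/H]\to C$ is proper. All
but finitely many of its fibers have dimension $h$. Since $\tilde P_C$ is reduced,
its singular locus has dimension $\leq h$. This locus is $H$-invariant, hence a
finite union of orbits, and so its image in $\tilde C$ is finite. \qed

\begin{lem}\label{ann.lem}
For every $a\in F$ there is a finite set $\Xi_a\subset F$ with the following
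property. If $L\supset F$ is a test field with $|a|\leq 1$, and no $c\in\Xi_a$
satisfies $|\rho\epsilon|<|c|<|\rho|$, then $C:=C(a,\rho,\epsilon)$ is good.
\end{lem}

Proof. By (\ref{def.lem}) and the compactness theorem of first order logic, it is
enough to prove that $C$ is good if no $c\in F$ at all satisfies
$|\rho\epsilon|<|c|<|\rho|$. Replace $x$ by $x-a$. Set
$\delta:=|\rho||\epsilon|^{1/2}$, which is not in the divisible group $|F^*|$, and
give $F(x)$ the monomial valuation with $|x|=\delta$. Let $E$ be the function
field of $P\times_A\spec F$.

\medskip
\ref{ann.lem}.1 (A valuation on $E$)
Extend the valuation to an algebraic closure $\Omega$ of $F(x)$. By properness,
$\spec\Omega^\circ\to A_m$ lifts to $P$. The orbit map
$H_{\Omega^\circ}\to P\times_{A_m}\spec\Omega^\circ$ is finite, and an isomorphism
on the generic fiber. The local ring of $H_{\Omega^\circ}$ at the generic point of
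its closed fiber is a valuation ring of $\Omega(H)$. Restrict this valuation to
$E\subset\Omega(H)$.

Take an affine open subset of $P$ that contains the center of this valuation. Let
$\mathcal B\subset E^\circ$ be the integral closure, in $E$, of the ring generated
by $F(x)^\circ$ and the functions on this subset. Then
$$
E^\circ\ \mbox{is a localization of}\ \mathcal B.
\eqno{(*)}
$$
Indeed, we have just seen that $\Omega(H)^\circ$ is a localization of the integral
closure of $\mathcal B$ in $\Omega(H)$. The extension $\Omega(H)/E$ is normal, so
all primes above a given prime of $\mathcal B$ are conjugate. An element of
$E^\circ$ is therefore integral over the corresponding localization of
$\mathcal B$, and so belongs to it.

The residue field of $E$ has transcendence degree $h$ over that of $F$, the group
$|E^*|/|F^*|$ has rational rank $1$, and $E/F$ has transcendence degree $h+1$. So
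this is an Abhyankar valuation over the algebraically closed field $F$. By
\cite[3.4]{KK}, there are $\xi,z_1,\dots,z_h\in E$ such that $|\xi|$ generates
$|E^*|/|F^*|$, the $z_i$ are units with algebraically independent residues, and
$E$ lies in the inertia field of $F(\xi,\mathbf z)$. That is, $E^\circ$ is a
localization of an \'etale algebra over $F(\xi,\mathbf z)^\circ$. After scaling
and possibly inverting $\xi$, we may assume that $x/\xi^\nu$ is a unit of
$E^\circ$ for some $\nu\geq 1$.

\medskip
\ref{ann.lem}.2 (A nodal local ring)
Choose $\alpha,\beta\in L$ with $\alpha^\nu=\rho$ and $\beta^\nu=\rho\epsilon$.
Let $\OO_0$ be the local ring of
$$
\spec L^\circ[\xi/\alpha,\ \beta/\xi,\ z_1,\dots,z_h]
$$
at the generic point of the double locus of its closed fiber. We claim that
$\OO_0$ dominates $F(\xi,\mathbf z)^\circ$.

Let $c\in F^*$ with $|c\xi^i|<1$. If $i>0$ then $|c|^{-\nu/i}>\delta$, so
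$|c|^{-\nu/i}\geq|\rho|$ by our assumption. Hence
$c\xi^i=(c\alpha^i)(\xi/\alpha)^i$ is in the maximal ideal of $\OO_0$. The case
$i<0$ is similar, and $i=0$ is clear. A nonzero polynomial in $\xi$, with
coefficients in $F[\mathbf z]$, has a unique largest term. So it equals $c\xi^i$
times a unit of $\OO_0$, for some $c$ and $i$. This proves the claim. The same
argument shows that the local ring of $C$ at the marked point dominates
$F(x)^\circ$.

Let $\OO_1$ be a localization of $E^\circ\otimes_{F(\xi,\mathbf z)^\circ}\OO_0$ at
a prime that lies over both maximal ideals. It is essentially \'etale over
$\OO_0$, hence normal, and its fraction field is that of $P_C$. It dominates
$E^\circ$. Both $y=x/\rho$ and $y'=\rho\epsilon/x$ are in its maximal ideal, since
up to units they are $(\xi/\alpha)^\nu$ and $(\beta/\xi)^\nu$. So $\OO_1$
dominates the local ring $\OO_2$ of a point of $P_C$ over the marked point.

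\medskip
\ref{ann.lem}.3 (Comparison)
The normal ring $\OO_2$ contains $F(x)^\circ$, and so it contains $\mathcal B$.
By $(*)$ it contains $E^\circ$. By normality it also contains $\xi/\alpha$ and
$\beta/\xi$. Hence $\OO_2=\OO_1$.

Thus $P_C$ is \'etale over the scheme in (\ref{ann.lem}.2) near this point, and
the preimage of the marked point is the double locus, which has dimension $h$.
A general closed point of it shows that $C$ is good. \qed

\section{Equivariant nodal fibrations}\label{sec.3}

\begin{say}[Trees of discs]\label{tree.say}
Let $K$ be the algebraic closure of a complete, discretely valued field, and
$V:=K^\circ$. For $\alpha\in K$ and $\gamma\in K^*$, write
$\dd(\alpha,\gamma):=\{|x-\alpha|\leq|\gamma|\}$. We call these {\it $K$-discs.}

Let $\cD$ be a finite set of $K$-discs inside $\dd(0,1)$. Assume that it contains
$\dd(0,1)$, and the smallest disc around any two of its members. The {\it tree}
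of $\cD$ is the normalized blow-up $C\to\spec V[x]$ of the product of the ideals
$(x-\alpha,\gamma)$, where $\dd(\alpha,\gamma)\in\cD$. Its closed fiber has one
smooth component for each member of $\cD$. At every closed point of $\tilde C$,
the local ring of $C$ is that of a chart at its marked point.
\begin{enumerate}
\item At a smooth point this is a disc chart, whose open disc contains no member
of $\cD$.
\item At a node it is $C(\alpha,\rho,\epsilon)$, where
$\dd(\alpha,\rho\epsilon)\subsetneq\dd(\alpha,\rho)$ are members of $\cD$ with no
member between them.
\end{enumerate}
In particular, components that meet belong to discs of different radii.
\end{say}

\begin{prop}\label{nodal.prop}
There is a nonzero, $G$-invariant ideal $J\subset A[x]$ with the following
property. Let $V$ be as in (\ref{tree.say}), let $b:A\to V$ be injective on $R$,
and let $C$ be the normalized blow-up of $JV[x]$. Then
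\begin{enumerate}
\item $C$ is the tree of a set $\cD$ of discs.
\item The preimage in $P_C$ of a closed point of $\tilde C$ is one $H$-orbit.
Along it, $\tilde P_C$ is smooth if the point is smooth, and nodal if the point
is a node.
\item The irreducible components of $\tilde P_C$ are the preimages of those of
$\tilde C$, and they are smooth.
\end{enumerate}
\end{prop}

Proof. Take $\Sigma$ as in (\ref{disc.lem}), and enlarge it so that it is nonempty
and invariant under $\operatorname{Aut}(F/\Frac A)$. Let $\Xi\subset F$ be a finite
invariant set that contains $\Xi_a$ and $a-a'$ for all $a,a'\in\Sigma$. In
particular $0\in\Xi$. Let $\lambda$ be a new variable. For suitable $0\neq d\in A$
and $q\geq 1$, the polynomial
$$
\Phi:=d\prod_{a\in\Sigma,\ c\in\Xi}(x-a+\lambda c)^q
$$
lies in $A[x,\lambda]$. Let $J$ be the smallest $G$-invariant ideal that contains
the coefficients of the powers of $\lambda$ in $\Phi$.

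The coordinate ring of $G$ has a basis of monomials. If we pull back $\Phi$ by the
action, then $J$ is generated by the coefficients with respect to these monomials
and the powers of $\lambda$. By (\ref{setup.not}.1), $J$ is the unit ideal on the
generic part.

\medskip
\ref{nodal.prop}.4 (Generic translation)
Give $K(G)(\lambda)$ the Gauss valuation, and extend it to an algebraic closure
$L$. Note that $|L^*|=|K^*|$. Let $g\in G(L^\circ)$ be the tautological point. The
translate $gb:A\to L^\circ$ is injective. Extend it to $F$; the image is algebraic
over $K(G)$. So (\ref{disc.lem}) and (\ref{ann.lem}) apply to $gb$.

Now $g$ identifies the line over $b$ with the line over $gb$, by a substitution
$x\mapsto\chi x+\beta$ with $|\chi|=1$ and $|\beta|\leq 1$. It also identifies the
two pull-backs of $P$. Replace each $a\in\Sigma$ by $(a-\beta)/\chi$, and each
$c\in\Xi$ by $c/\chi$. From now on $\Sigma$ and $\Xi$ denote these subsets of $L$.
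The conclusions of (\ref{disc.lem}) and (\ref{ann.lem}) then hold for
$b:A\to L^\circ$. Furthermore, $JV[x]$ is generated by the coefficients, with
respect to $G$ and $\lambda$, of
$$
\Psi=d'\prod_{a,c}(x-\theta_{a,c})^q,\qquad
\theta_{a,c}:=a-\lambda c,\quad d'\in L^*.
$$

\medskip
\ref{nodal.prop}.5 (The tree)
Let $\theta=\theta_{a,c}$. Then $\theta\notin K$, since $JK[x]$ is the unit ideal.
The extension $L/K$ has the same transcendence degree as its residue field
extension. So some rational function of $\theta$ over $K$ has transcendental
residue. Factoring it, we find $\alpha\in K$ and $\gamma\in K^*$ such that
$(\theta-\alpha)/\gamma$ is a unit with transcendental residue.

Let $w$ be any valuation of $K(x)$ that extends the valuation of $K$. Take its
Gauss extension to $K(x)(G)(\lambda)$, and extend this to $L(x)$, compatibly with
the valuation of $L$. The residue fields of $w$ and of $L$ are algebraically
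disjoint over that of $K$. Hence
$$
|x-\theta|=\max\bigl(|x-\alpha|_w,\ |\gamma|\bigr).
$$
Taking the product, we see that $JV[x]$ has the same normalized blow-up as the
product of the fractional ideals $(x-\alpha,\gamma)$. The factors with
$|\theta|>1$ are principal, and can be dropped.

We also see that $\dd_{a,c}:=\dd(\alpha,\gamma)$ is the smallest $K$-disc that
contains $\theta_{a,c}$, and that it lies in every open disc over $K$ that
contains $\theta_{a,c}$. For $\alpha'\in K$ we have
$|\theta_{a,c}-\alpha'|=\max(|a-\alpha'|,|c|)$. So $\dd_{a,c}$ is also the smallest
$K$-disc that contains $a$ and has radius $\geq|c|$.

Let $\cD$ consist of $\dd(0,1)$ and the $\dd_{a,c}$ contained in it. If
$\dd_{a,c}$ and $\dd_{a',c'}$ are disjoint, then the smallest disc around both is
$\dd_{a,a-a'}$. This proves (1).

\medskip
\ref{nodal.prop}.6 (All charts are good)
At a smooth point of $\tilde C$, the open disc contains no $a\in\Sigma$, for
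otherwise it would contain $\dd_{a,0}$. So the chart is good over $L$ by
(\ref{disc.lem}).

At a node, the inner disc $\dd(\alpha,\rho\epsilon)$ is one of the $\dd_{a,c}$,
and so it contains $a$. Over $L^\circ$, the charts $C(\alpha,\rho,\epsilon)$ and
$C(a,\rho,\epsilon)$ thus have the same local ring at the marked point. If
$c'\in\Xi$ satisfied $|\rho\epsilon|<|c'|<|\rho|$, then $\dd_{a,c'}$ would lie
strictly between the two discs, which is impossible. So the chart is good over
$L$ by (\ref{ann.lem}).

By (\ref{def.lem}), all these charts are good over $K$.

\medskip
Everything is defined over a discrete valuation subring of $V$. The coarse space
of $[P_C/H]$ is proper and birational over the normal scheme $C$, so its fibers
are connected. Goodness says that the fiber over each closed point of $\tilde C$
has an isolated point. So this fiber is one point, and (2) follows.

Thus $[\tilde P_C/H]\to\tilde C$ is a homeomorphism. Since $H$ is connected, this
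gives the bijection of irreducible components. Two distinct components pass
through each nodal point, so each of them is one of the two smooth branches.
This proves (3). \qed

\begin{say}[The inductive step]\label{step.say}
Let $P^\flat$ be the normalized blow-up of $J\OO_P$. It is again a model of $A_m$.
The sections of a $G$-linearized line bundle form a union of finitely generated
$G$-submodules. So $P^\flat$ has a $G$-equivariant projective compactification
over $A_{m-1}$, with a linearized ample line bundle.

Apply (\ref{red.prop}) to it. By (\ref{setup.not}.1), we can choose $S^\circ$ to
contain the generic part of $A_{m-1}$. We get a model $(Q,H')$ of $A_{m-1}$ and a
flat family
$$
N\to Q,\quad\mbox{with a finite morphism}\quad N\to P^\flat\times_{A_{m-1}}Q.
$$
By (\ref{red.prop}.3), $G\times H\times H'$ acts on $N$. Also by
(\ref{red.prop}.3), if $\spec V\to Q$ is injective on $R$, then the pull-back
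$N_V$ is the scheme $P_C$ of (\ref{nodal.prop}).
\end{say}

\section{Resolution of the nodal families}\label{sec.4}

The blow-ups in the next lemma are modeled on \cite[3.6]{dJ96}.

\begin{lem}\label{res.lem}
Let $N\to Q$ be as in (\ref{step.say}). Let $W$ be a regular, integral $Q$-scheme
of finite type that dominates $\spec R$. Let $D=\sum D_i$ be an snc divisor on
$W$, such that $N_W:=N\times_QW$ is smooth over $W\setminus D$.

Then, by repeatedly blowing up irreducible components of the preimage of $D$, we
obtain $W'\to N_W$ such that $W'\to W$ is semistable.
\end{lem}

Proof. Every local ring of $W$ at a nongeneric point is dominated by a discrete
valuation ring of its function field. So (\ref{nodal.prop}) shows that the
geometric fibers of $N_W\to W$ are smooth or nodal at each closed point.

\medskip
\ref{res.lem}.1 (Local equations)
Let $\zeta$ be a singular point of a fiber. Choose $h$ functions near $\zeta$ that
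restrict to \'etale coordinates on the double locus of this fiber. They make
$N_W$ a flat family of nodal curves over $W\times\A^h$ near $\zeta$. By
\cite[Tag 0CBY]{Stacks}, $N_W$ is \'etale locally of the form
$$
(y_1y_2=\phi)\subset\A^2\times B,
$$
where $B\to W$ is smooth of relative dimension $h$, and $\phi$ is a function on
$B$. Let $o\in B$ be the point under $\zeta$. The double locus has dimension $h$,
so $\phi$ vanishes on the fiber of $B\to W$ near $o$. We claim that, up to a unit,
$\phi=\prod t_i^{a_i}$, where $t_i$ is a local equation of $D_i$.

Assume that a component of $(\phi=0)$ through $o$ dominates $W$. Choose a complete
discrete valuation ring $V_0$, with algebraically closed residue field, and a map
$\spec V_0\to B$ that sends the closed point to $o$ and the generic point to the
generic point of this component. Base change by $\spec V_0\to W$. After a finite
extension of $V_0$, the tree $C$ of (\ref{nodal.prop}) is defined over $V_0$.

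We now have a section of $B_{V_0}$, through a point over $o$, along which $\phi$
vanishes. The generic fiber of $N_{V_0}$ is smooth, so $\phi\neq 0$. Write
$\phi=\gamma\phi_1$, where $\gamma$ is in the maximal ideal of $V_0$, and $\phi_1$
is not identically $0$ on the closed fiber. Then $\phi_1$ still vanishes along the
section, so $h\geq 1$.

Our point lies over a node of $C$. By (\ref{nodal.prop}.3), the coordinate $y$ of
the annulus chart vanishes exactly along one branch of the closed fiber, say
along $(y_1=\gamma=0)$. The subscheme $(y_2=\phi_1=0)$ has dimension $h+1$, and it
meets this branch in dimension $h-1$. This contradicts Krull's principal ideal
theorem.

So each component of $(\phi=0)$ through $o$ lies over a prime divisor of $W$. The
family $N_W$ is not smooth over this divisor, so it is one of the $D_i$. The
claim follows.

\medskip
\ref{res.lem}.2 (The branches are not interchanged)
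Let $\eta$ be the generic point of $D_i$, and $K$ the algebraic closure of the
fraction field of $\hat\OO_{W,\eta}$. By (\ref{nodal.prop}), the components of the
geometric fiber over $\eta$ are smooth, and they correspond to the discs in $\cD$.
The Galois group preserves the radii. So distinct conjugate components are
disjoint, by the last sentence of (\ref{tree.say}). Hence
$$
\mbox{every irreducible component of the fiber over $\eta$ is smooth over $\eta$.}
\eqno{(**)}
$$

\medskip
\ref{res.lem}.3 (Blowing up)
Let $E$ be an irreducible component of the preimage of $D_i$, passing through a
point with equation $y_1y_2=\prod t_j^{a_j}$. If $a_i=0$, then $E$ is Cartier
there. If $a_i>0$, then by $(**)$ its ideal is $(y_1,t_i)$, up to interchanging
$y_1$ and $y_2$. The blow-up of $E$ has two charts, with equations
$$
y_1'y_2=t_i^{-1}\textstyle\prod t_j^{a_j}\qquad\mbox{and}\qquad y_1t'=t_i.
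$$
So the new family is flat over $W$, with local equations of the same form. It
still satisfies $(**)$, since a new component over $\eta$ is a $\PP^1$-bundle over
a component of the double locus.

Set $a:=\sum a_j$. If $a=1$, the blow-up is locally an isomorphism. If $a\geq 2$
and $a_i>0$, then $E$ is not Cartier, and the new values are at most $a-1$. Thus
blowing up the birational transforms of all components, one after another, lowers
the maximum of $a$ if this is $\geq 2$.

In the end, the family is everywhere either smooth, or \'etale locally given by
$y_1y_2=t_i$. By $(**)$ the components of the preimage of $D$ are regular. So the
family is semistable. \qed

\begin{say}[The tower]\label{tower.say}
Start with a model $(P_n,H_n)$ of $A_n$. Applying (\ref{step.say}) repeatedly, we
get models $(P_m,H_m)$ of $A_m$, ideals $J_m$, and families $N_m\to P_{m-1}$.

Let $Z_0\subsetneq\spec R$ be a closed subset that contains $(t=0)$, and outside
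which all $J_m$ are trivial, all $P_m$ are torsors over $A_m$, and
$N_m=P_m\times_{A_{m-1}}P_{m-1}$. In case (II) we can take $Z_0=(t=0)$, by
$T$-invariance. We choose $W_0\to P_0$, and a base $S'$, in one of two ways.

\medskip
\ref{tower.say}.1 (With base change)
Assume that we are in case (I), with $S=\spec R$ as in Theorem~\ref{main.thm}.
Take a finite cover of $[P_0/H_0]$ by an integral scheme. By Chow's lemma and
de~Jong's theorem (see \cite[5.15]{dJ97} or \cite[1.2.5]{Tem17}), it is dominated
by a regular, projective alteration $S'\to S$, on which the preimage of $Z_0$ is
contained in an snc divisor $D$.

Let $W_0\to S'$ be the $H_0$-torsor given by $S'\to[P_0/H_0]$. The map
$W_0\to P_0\times_SS'$ is finite, and birational onto the main component. So $W_0$
is the normalization of this component, and $G$ acts on it. Let $D_0$ be the
preimage of $D$.

\medskip
\ref{tower.say}.2 (Without base change)
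Assume that $R$ is a Dedekind domain; this includes case (II). Set $S':=\spec R$,
$D:=Z_0$ and $W_0:=P_0$. Let $D_0$ be the reduced preimage of $D$.

The closed fibers of $P_0$ have dimension $\dim H_0$, so they contain no nonempty,
invariant, closed subsets of smaller dimension. Since $P_0$ is normal and $D_0$ is
reduced, their nonregular loci are such subsets. Hence $W_0$ and $D_0$ are regular.

\medskip
Given $W_{m-1}\to P_{m-1}$, apply (\ref{res.lem}) to $N_m\times_{P_{m-1}}W_{m-1}$.
We get $W_m\to P_m$. Set $\bH_m:=H_0\times\cdots\times H_m$. The group
$G\times\bH_m$ is smooth with connected fibers, so it leaves invariant each
irreducible component that we blow up. Thus it acts on $W_m$. By induction, the
following hold.
\begin{enumerate}
\item[(a)] $W_m\to W_0$ is semistable with respect to $D_0$.
\item[(b)] $\cW_m:=[W_m/\bH_m]\to A_m\times_RS'$ is proper, and an isomorphism
over $S'\setminus D$.
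\end{enumerate}
\end{say}

\section{Tubes}\label{sec.5}

\begin{say}[Passing to a torus bundle]\label{torus.say}
For Theorems~\ref{main.thm} and~\ref{arith.thm} we are in case (I), with
$S=\spec R$. Choose $0\neq t\in R$ such that $X$ is smooth over $R[1/t]$. Let
$\hat X\to X$ be the $\mathbb G_m$-torsor of an ample line bundle. Set
$T:=\mathbb G_m$, $X':=X$ and $s:=0$.

For Theorem~\ref{field.thm} we are in case (II). Let $X'\to X$ be obtained by
blowing up $X\setminus U$, and the closures of the components
$\Delta_1,\dots,\Delta_s$ of $\Delta$. This is an isomorphism over $U$, and these
$s+1$ subschemes pull back to Cartier divisors on $X'$. Let $\hat X\to X'$ be the
torsor under $T:=\mathbb G_m^{s+2}$ given by their line bundles and by an ample
line bundle. The canonical sections of the divisors give $T$-eigenfunctions
$t,x_1,\dots,x_s$ on $\hat X$. Since $\Delta$ is snc, the map
$(t,x_1,\dots,x_s):\hat X\to\A^{s+1}$ is smooth where $t\neq 0$.

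In both cases $\hat X$ is quasi-affine. Adding more eigenfunctions, we get a
$T$-equivariant immersion $\hat X\subset A_n$, such that $\hat X\to A_s$ is smooth
where $t\neq 0$.

Let $\bar X\subset A_n$ be the closure, $c$ its codimension, and $f_j$ generators
of its ideal. For some $e\geq 1$,
$$
\mbox{the $c\times c$ minors of $(\partial f_j/\partial x_i)_{i>s}$ generate an
ideal of $\OO_{\hat X}$ containing $t^e$.}
\eqno{(\ref{torus.say}.1)}
$$
We define the group $G$ of (\ref{setup.not}) by $M_i:=2e$ for $i\leq s$, and
$M_i:=e$ for $i>s$. Write $t^Mu$ for the vector $(t^{M_i}u_i)$.
\end{say}

\begin{say}[The first model]\label{first.say}
Consider the map
$$
\mu:A_n\times\A^n_u\to A_n,\qquad (\mathbf x,u)\mapsto\mathbf x+t^Mu.
$$
Let $v\in\Ga^n$ act on $\A^n_u$ by $u\mapsto u-v$, and let $T$ act on $\A^n_u$ so
that $\mu$ is $T$-equivariant. Then $\mu$ is $\Ga^n$-invariant, so
$\mu^{-1}(\bar X)$ is $G$-invariant.

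Take the closure of the generic part of $\mu^{-1}(\bar X)$ in $A_n\times\PP^n$. By
(\ref{setup.not}.1), it is flat over the generic part of $A_n$. So it gives a
rational map from $A_n$ to a Hilbert scheme. Take the closure of the graph, blow
up the invariant ideals $(x_i,t^{2e})$ for $i\leq s$, and normalize. The result is
a model $P_n$ of $A_n$, with $H_n$ trivial.

Let $W:=W_n$ and $\bH:=\bH_n$ be obtained from $P_n$ as in (\ref{tower.say}). The
universal family gives a closed, $G\times\bH$-invariant subscheme
$$
Z\subset W\times\A^n_u,
$$
which is flat over $W$. It agrees with the pull-back of $\mu^{-1}(\bar X)$ over the
generic part, and in case (II) over $(t\neq0)$.

Let $\bar Y:=Z\cap(u=0)$, a closed subscheme of $W$ that maps to $\bar X$. Since
$\Ga^n$ acts simply transitively on $\A^n_u$, the action gives an isomorphism
$$
\Ga^n\times\bar Y\cong Z.
\eqno{(\ref{first.say}.1)}
$$
Under it, the function $x_i$ on $\bar Y$ corresponds to $x_i+t^{M_i}u_i$. By
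flatness, the generic part of $Z$ is dense, hence so is that of $\bar Y$. Let
$\hat Y\subset\bar Y$ be the open subscheme that lies over $\hat X$.
\end{say}

\begin{lem}\label{trans.lem}
For every $w\in\hat Y$, the projection $Z\to W\times\A^s$, given by
$u_1,\dots,u_s$, is smooth at $(w,0)$.
\end{lem}

Proof. This is clear if $w$ is in the generic part. Otherwise, choose a discrete
valuation ring $V$ and a map $\spec V\to\hat Y$ that sends the closed point to $w$
and the generic point to the generic part. Let $\mathbf p\in\hat X(V)$ be its
image. Since $Z$ is flat over $W$, it is enough to show that $Z_V\to\A^s_V$ is
smooth at the origin of the closed fiber.

Put the matrix $(\partial f_j/\partial x_i)_{i>s}$, evaluated at $\mathbf p$, into
Smith normal form. By (\ref{torus.say}.1), we get $V$-linear combinations
$f'_1,\dots,f'_c$ of the $f_j$, such that the differential of $f'_j$ in the
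variables $x_{s+1},\dots,x_n$ is $d_j\ell_j$. Here $d_j$ divides $t^e$, and the
linear forms $\ell_j$ are independent over the residue field. By Taylor's formula,
$$
\frac{f'_j(\mathbf p+t^Mu)}{t^ed_j}
=\ell_j(u_{s+1},\dots,u_n)+\frac{t^e}{d_j}\,\psi_j(u),
$$
where $\psi_j\in V[u]$ has no constant term, and its linear part involves only
$u_1,\dots,u_s$.

These $c$ polynomials define a scheme $Z'$ that is smooth over $\A^s_V$ at the
origin. It contains $Z_V$, since $Z_V$ is flat over $V$. Both generic fibers have
dimension $n-c$ at the origin, and the local ring of $Z'$ at the origin of the
closed fiber is a domain. So $Z_V=Z'$ near this point. \qed

\begin{say}[Proof of Theorems~\ref{main.thm}--\ref{field.thm}]\label{end.say}
Use (\ref{tower.say}.1) for Theorem~\ref{main.thm}, and (\ref{tower.say}.2) for
the other two. Near $\hat Y\times\{0\}$, the scheme $Z$ is smooth over $W$ by
(\ref{trans.lem}), and smooth over $\hat Y$ by (\ref{first.say}.1). Both
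projections are over $S'$. Now use (\ref{tower.say}.a). We see that $\hat Y$ is
regular, and that the reduced preimage of $D$ is snc. In the situation of
(\ref{tower.say}.1), $W_0$ is smooth over $S'$, so $\hat Y\to S'$ is semistable.

The scheme $\hat Y$ is invariant under $T\times\bH$. By (\ref{tower.say}.b), the
map $[\hat Y/\bH]\to\hat X\times_RS'$ is proper. It is an isomorphism over the
generic part, and in case (II) over $(t\neq 0)$. Set
$$
\cY:=[\hat Y/(T\times\bH)].
$$
Dividing by $T$, we get a proper morphism from $\cY$ to $X\times_SS'$ in case (I),
and to $X'$ in case (II). This proves Theorem~\ref{main.thm}. It also proves
Theorem~\ref{arith.thm}, since the fibers of $\cY$ outside $D$ are smooth.

In case (II), $\pi:\cY\to X$ is an isomorphism over $U$, and $\cY$ is smooth since
$k$ is perfect. It remains to check that $(tx_1\cdots x_s=0)$ has snc support on
$\hat Y$. By (\ref{first.say}.1), it is enough to check this for the function
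$t\prod_{i\leq s}(x_i+t^{2e}u_i)$ on $Z$, at the points $(w,0)$.

The ideal $(x_i,t^{2e})$ is principal in $\OO_{W,w}$. If $t^{2e}$ generates it,
then $x_i+t^{2e}u_i=t^{2e}(u_i+\phi_i)$ for some $\phi_i\in\OO_{W,w}$. If not, then
$x_i$ divides $t^{2e}$, and $x_i+t^{2e}u_i$ is $x_i$ times a unit. So the support
is the union of the preimage of $D$ and of some of the divisors $(u_i+\phi_i=0)$.
This is snc by (\ref{trans.lem}). \qed
\end{say}

\begin{say}[Proof of Complement~\ref{proj.comp}]
Call a line bundle on one of our stacks {\it relatively ample} if its pull-back
to a finite cover by a scheme is. A power of any line bundle descends to the
coarse space. Indeed, \'etale locally on the coarse space the stack has a finite,
flat cover on which the line bundle is trivial, and we can take norms. Ampleness
can be tested on finite covers. So it is enough to find a relatively ample line
bundle on $\cY$.

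The map $\cW_0\to S'$ is quasi-finite. By (\ref{nodal.prop}.2), so is the map
$$
[(N_m\times_{P_{m-1}}W_{m-1})/\bH_m]\to
(\operatorname{Bl}_{J_m}A_m)\times_{A_{m-1}}\cW_{m-1}.
$$
We get $\cW_m$ from its source by blowing up invariant ideals. By induction, a
suitable product of the pull-backs of these ideals and of the $J_m$ is a
$T$-linearized line bundle on $\cW_n$ that is ample over $A_n\times_RS'$. Its
restriction to $[\hat Y/\bH]$ descends to $\cY$. Finally, $X'\to X$ is
projective. \qed
\end{say}

\begin{say}[Proof of Corollary~\ref{finite.cor}]
We use the argument of \cite{KV}. Apply Theorem~\ref{main.thm} to a projective
model of $X_K$. We get a semistable orbifold $\cY$ over the valuation ring of a
finite extension $K'$, with projective coarse space $Y$. The stabilizers act
faithfully on the sum $\mathcal E$ of the tautological bundles of $\cY$. Let $r$
be its rank, and choose $\nu>r+\dim X_K$.

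Let $\mathcal P\to\cY$ be the bundle of lines in $(\mathcal E\oplus\OO)^{\oplus\nu}$,
and $\ell$ its relative dimension. Its coarse space $M$ is projective. Let
$\mathcal P^\circ$ be the open subset where the $\nu$ vectors span
$\mathcal E\oplus\OO$. It has trivial stabilizers, so it is a semistable, open
subscheme of $M$. Its complement has codimension $\nu-r$ in the fibers over $\cY$.
Thus the complement meets the closed fiber of $M$ in dimension $<\ell$.

In the closed fiber of $M$, intersect $\ell$ general hypersurfaces of large
degree. The intersection lies in $\mathcal P^\circ$, and it is transversal to all
strata by Bertini's theorem. It is finite over the closed fiber of $Y$ by
\cite[3.1]{KV}. Lifting the hypersurfaces to $M$, we get a projective, strictly
semistable scheme that is finite and surjective over $Y$. Its generic fiber is
flat over $X_{K'}$, since both are regular of the same dimension. \qed
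\end{say}

\begin{thebibliography}{KKMS73}

\bibitem[AS02]{AS} A.~Abbes and T.~Saito, \emph{Ramification of local fields with
imperfect residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem[AdJ97]{AdJ} D.~Abramovich and A.~J. de~Jong, \emph{Smoothness,
semistability, and toroidal geometry}, J. Algebraic Geom. \textbf{6} (1997),
789--801.

\bibitem[AK00]{AbK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in
characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[ALT18]{ALT} K.~Adiprasito, G.~Liu, and M.~Temkin, \emph{Semistable
reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[AK10]{AlK} V.~Alexeev and A.~Knutson, \emph{Complete moduli spaces of
branchvarieties}, J. Reine Angew. Math. \textbf{639} (2010), 39--71.

\bibitem[BP96]{BP} F.~Bogomolov and T.~Pantev, \emph{Weak Hironaka theorem},
Math. Res. Lett. \textbf{3} (1996), 299--307.

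\bibitem[BLR95]{BLR} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{Formal and
rigid geometry IV. The reduced fibre theorem}, Invent. Math. \textbf{119} (1995),
361--398.

\bibitem[CP19]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of
arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem[dJ96]{dJ96} A.~J. de~Jong, \emph{Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[dJ97]{dJ97} A.~J. de~Jong, \emph{Families of curves and alterations},
Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem[DM69]{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the
space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem[EHKV01]{EHKV} D.~Edidin, B.~Hassett, A.~Kresch, and A.~Vistoli,
\emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001),
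761--777.

\bibitem[Har03]{Har} U.~Hartl, \emph{Semi-stable models for rigid-analytic
spaces}, Manuscripta Math. \textbf{110} (2003), 365--380.

\bibitem[Hir64]{Hir} H.~Hironaka, \emph{Resolution of singularities of an
algebraic variety over a field of characteristic zero I, II}, Ann. of Math.
\textbf{79} (1964), 109--326.

\bibitem[HL16]{HL} E.~Hrushovski and F.~Loeser, \emph{Non-archimedean tame
topology and stably dominated types}, Ann. of Math. Studies 192, Princeton Univ.
Press, 2016.

\bibitem[JS26]{JS} \emph{Report on the first Jane Street Math+AI Workshop},
arXiv:2612.50916.

\bibitem[KM97]{KM} S.~Keel and S.~Mori, \emph{Quotients by groupoids}, Ann. of
Math. \textbf{145} (1997), 193--213.

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat,
\emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KK05]{KK} H.~Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local
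uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38}
(2005), 833--846.

\bibitem[KO25]{KO} J.~Koll\'ar and W.~Ou, \emph{Orbifold modifications of complex
analytic spaces}, arXiv:2512.20708.

\bibitem[KV04]{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of
Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math.
Soc. \textbf{36} (2004), 188--192.

\bibitem[Rob56]{Rob} A.~Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project},
\url{https://stacks.math.columbia.edu}.

\bibitem[Tem10]{Tem10} M.~Temkin, \emph{Stable modification of relative curves},
J. Algebraic Geom. \textbf{19} (2010), 603--677.

\bibitem[Tem17]{Tem17} M.~Temkin, \emph{Tame distillation and desingularization by
$p$-alterations}, Ann. of Math. \textbf{186} (2017), 97--126.

\bibitem[Tia26]{Tian} C.~Tian, \emph{Resolution of singularities in positive
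characteristic: Frobenius--Hasse towers and exceptional-history descent},
arXiv:2608.20066.

\end{thebibliography}

\end{document}
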